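\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\T{\mathbb T}\def\HH{\mathbb H}
\def\aa{\mathfrak a}\def\bb{\mathfrak b}
\def\cE{\mathcal E}\def\cX{\mathcal X}\def\cS{\mathcal S}
\def\cF{\mathcal F}\def\cK{\mathcal K}\def\cO{\mathcal O}
\def\Sp{\mathrm{Sp}}\def\GL{\mathrm{GL}}\def\Ad{\operatorname{Ad}}

\begin{document}

\begin{center}
{\Large\bf SUPERRIGID ACTIONS ON NONCOMMUTATIVE TORI}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For any irrational $\theta$, let $R_\theta$ be the II$_1$ factor generated by the noncommutative torus of dimension $2g$ in the representation given by its invariant state. We show that, for $g\ge2$, every irreducible $\Sp(2g,\Z)$-covariant module of finite dimension over $R_\theta$ carries a connection of constant curvature, and we classify these actions up to outer conjugacy. The same superrigidity holds for certain arithmetic lattices $\Gamma$ of $\Sp(n,1)$, $n\ge3$, where it passes to the property (T) factors $R_\theta\rtimes\Gamma$. For non-quadratic $\theta$, these factors are classified by the same arithmetic as the irrational rotation $C^*$-algebras. For quadratic $\theta$, their fundamental group is infinite cyclic. For the golden ratio it is generated by $\theta^g$.
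\end{abstract}

\section*{Introduction}

A group acts ergodically on a unital $C^*$-algebra if the only fixed elements are the scalars. When the group is compact, there is exactly one invariant state and it is a trace \cite{St,HLS}. Bambozzi, Murro and Pinamonti \cite{BMP} reached the same conclusion for a basic non-compact example, the action of $\Sp(2g,\Z)$ on the noncommutative torus with irrational parameter $\theta$. This dynamical system therefore has a canonical covariant representation. In it the torus generates a factor $R_\theta$, which is the hyperfinite II$_1$ factor for every $\theta$. The parameter, the $K$-theory and the smooth structure have all disappeared from the algebra.

One would like to know how much of them can be recovered from the dynamics, that is, from the outer conjugacy class of the action or even from the crossed product alone. For an amenable group of symmetries, nothing can \cite{Oc}. For non-amenable subgroups $\Gamma$ of $\mathrm{SL}(2,\Z)$, the factors $R_\theta\rtimes\Gamma$ were studied by Popa \cite{Po2} and by Nicoara, Popa and Sasyk \cite{NPS}. The latter proved that each isomorphism class contains only countably many of them. Their separability argument works in higher dimension too, but it does not decide whether two given irrational parameters lead to the same factor.

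Here we treat two classes of groups: the subgroups of finite index in $\Sp(2g,\Z)$ with $g\geq2$, and the groups of integer points of $\Sp(n,1)$ with $n\ge3$, which act on the torus with $g=2n+2$. We prove a cocycle superrigidity theorem for both. Every irreducible covariant $R_\theta$-module of finite dimension, although a purely measurable object, is either free or one of the Heisenberg modules of Connes and Rieffel \cite{Co1,Ri3}. It follows that the action of $\Sp(2g,\Z)$ has $\pm\theta$ modulo $2$ as a complete invariant of outer conjugacy. For congruence lattices $\Gamma$ in $\Sp(n,1)$, the crossed product $M_\theta=R_\theta\rtimes\Gamma$ already suffices. If $\theta$ is not quadratic, then $M_{\theta'}$ is isomorphic to the amplification $M_\theta^t$ if and only if
\begin{equation}\tag{$*$}\label{star}
\theta'=\frac{a\theta+b}{c\theta+d},\qquad t=|c\theta+d|^{g}\qquad\text{for some }\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\GL(2,\Z).
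\end{equation}
This is the relation between $\theta$ and $\theta'$ that governs Morita equivalence of irrational rotation $C^*$-algebras \cite{PiV,Ri1}. If $\theta$ is quadratic, the fundamental group $\cF(M_\theta)=\{t: M_\theta^t\cong M_\theta\}$ is infinite cyclic and consists of units of $\Q(\theta)$.

The factors $M_\theta$ have property (T). By Connes' theorem \cite{Co2,CJ} the fundamental group of such a factor is countable, and examples where it is trivial were first given in \cite{CDHK}. We know of no earlier property (T) factor whose fundamental group was shown to be non-trivial.

The idea of the proof is to compare a module with its translates under the gauge action of $\R^{2g}$. A small translate is almost isomorphic to the module. Property (T), applied to the stabilizer of a vector in the ambient Lie group, turns these approximate isomorphisms into an equivariant family of exact ones. The Howe--Moore theorem then forces the family to compose like the translations themselves, up to scalars.

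The use of property (T) for stabilizers of a linear action comes from the work of Popa and Vaes \cite{PV1} on $\mathrm{SL}(n,\Z)$ acting on $\R^n$ and $\T^n$. Cocycle rigidity on the hyperfinite factor goes back to Popa's study of noncommutative Bernoulli shifts \cite{Po1}. The covariance of Heisenberg modules under the metaplectic representation is known, see e.g.\ \cite{CL}. The passage from actions to crossed products relies on \cite{PV2,IPP}. We do not treat $g=1$, where the stabilizers are amenable, nor the crossed products by $\Sp(2g,\Z)$ itself. For quadratic $\theta$ we do not determine the full isomorphism class of $M_\theta$.

Section 1 introduces the groups, the covariant modules and the equivalences given by \eqref{star}. Section 2 contains the superrigidity theorem and the classification of the actions. Section 3 deals with the crossed products.

\section{Noncommutative tori and covariant modules}

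Let $\Lambda\cong\Z^{2g}$ carry a unimodular alternating form $\sigma$. Put $V=\Lambda\otimes\R$ and $e(t)=\exp(2\pi it)$. For irrational $\theta$, let $R_\theta$ be the von Neumann algebra generated by the regular representation of the relations
\begin{equation}\label{weyl}
W_mW_{m'}=e\big(\tfrac12\theta\sigma(m,m')\big)W_{m+m'},\qquad m,m'\in\Lambda .
\end{equation}
The parameter of \cite{BMP} is $h=\pi\theta$. The algebra $R_\theta$ is a hyperfinite II$_1$ factor, and its trace vanishes on $W_m$ for $m\ne0$. The groups $\Sp(\Lambda,\sigma)$ and $V$ act on it by
\[
\Phi_\gamma(W_m)=W_{\gamma m},\qquad \alpha_v(W_m)=e(\sigma(v,m))W_m ,
\]
and $\Phi_\gamma\alpha_v=\alpha_{\gamma v}\Phi_\gamma$.

\begin{defn}
We consider subgroups $\Gamma\subset\Sp(\Lambda,\sigma)$ of two types.
\begin{itemize}
\item[(S)] Here $g\ge2$, $G=\Sp(V,\sigma)$, and $\Gamma$ has finite index in $\Sp(\Lambda,\sigma)$.
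\item[(Q)] Here $n\ge3$, $g=2n+2$, $V=\HH^{n+1}$ and $\Lambda=\cO^{n+1}$, where $\cO=\Z+\Z\mathbf i+\Z\mathbf j+\Z\mathbf k$. We set
\[
\langle x,y\rangle=\bar x_1y_1+\dots+\bar x_ny_n-\bar x_0y_0,\qquad \sigma(x,y)=\operatorname{Re}\big(\langle x,y\rangle\mathbf i\big).
\]
The group $G=\Sp(n,1)$ consists of the $\HH$-linear isometries of $\langle\cdot,\cdot\rangle$, and $\Gamma$ has finite index in $G\cap\GL(\Lambda)$.
\end{itemize}
\end{defn}

In both cases $G$ is a connected simple Lie group with centre $\{\pm1\}$, and $\Gamma$ is a Zariski dense lattice in it. In particular, the $\Gamma$-orbit of every non-zero vector is infinite.

\begin{notation}
Let $D$ be the commutant of $\Gamma$ in $\operatorname{End}(V)$. It is $\R$ in case (S), and it consists of the right multiplications by quaternions in case (Q). The $\Gamma$-invariant alternating forms on $V$ are the forms $\sigma(s\,\cdot,\cdot)$, where $s$ lies in the space $D^+$ of $\sigma$-selfadjoint elements of $D$. We have $D^+=\R$ in case (S) and $D^+=\R+\R\mathbf j+\R\mathbf k$ in case (Q). The Pfaffian of $\sigma(s\,\cdot,\cdot)$ on $\Lambda$ has modulus $|s|^g$.

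A vector $y$ is called \emph{regular} if $y\ne0$ in case (S), and if $\langle y,y\rangle>0$ in case (Q). A pair $(x,y)$ is called regular if $\sigma(x,y)\neq0$ in case (S), and if $x,y$ span a positive definite quaternionic plane in case (Q).
\end{notation}

We collect the facts about these groups that will be used.

\begin{lemma}\label{groups}
\begin{enumerate}
\item[(a)] The stabilizer $P\subset G$ of a regular vector is perfect. It has a non-compact closed normal subgroup $P_0$ such that the pair $(P,P_0)$ has property (T).
\item[(b)] The stabilizer in $G$ of a regular pair is not compact.
\item[(c)] If $y\in\Lambda\otimes\Q$ is regular, the vectors with finite orbit under its stabilizer $\Gamma_y$ are those of $Dy$.
\item[(d)] For every automorphism $\delta$ of $\Gamma$ there is $f\in\GL(V)$ with $\delta(\gamma)=\pm f\gamma f^{-1}$ for all $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
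In case (Q), $P\cong\Sp(n-1,1)$ has property (T) by Kostant's theorem \cite{BHV}, and we take $P_0=P$. In case (S), $P$ is the semidirect product of $\Sp(2g-2,\R)$ with a Heisenberg group, and we take for $P_0$ the centre of the latter. Then $P$ contains $\mathrm{SL}(2,\R)\ltimes \mathrm{Heis}_3(\R)$, which has property (T) relative to $P_0$ \cite[Chapter 4]{CCJJV}. This proves (a). The stabilizers in (b) are isomorphic to $\Sp(2g-2,\R)$ and $\Sp(n-2,1)$.

For (c) in case (S), note that $\Gamma_y$ contains a power of the transvection along each vector of $\Lambda\cap y^\perp$. In case (Q), apply Borel's density theorem to the lattice $\Gamma_y$ of $\Sp(n-1,1)$. Finally, by strong rigidity \cite{Ma,Pr}, $\delta$ induces an automorphism of $G/\{\pm1\}$. Each such automorphism is inner in case (Q), and is conjugation by a symplectic similitude in case (S).
\end{proof}

\begin{defn}
A \emph{covariant module} over $R_\theta$ is a Hilbert space $H$ with a normal representation of $R_\theta$ such that $0<\dim_{R_\theta}H<\infty$, together with a projective unitary representation $U$ of $\Gamma$ satisfying $U_\gamma\aa U_\gamma^*=\Phi_\gamma(\aa)$. The commutant $N$ of $R_\theta$ in $H$ is then a II$_1$ factor, on which $\Gamma$ acts by $\Ad U$. We call $H$ \emph{irreducible} if this action is ergodic.
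\end{defn}

\begin{defn}
A \emph{$t$-equivalence} from $\theta$ to $\theta'$ is a covariant module $H$ over $R_\theta$ of dimension $t$, together with an identification of $N$ with a right action of $R_{\theta'}$, such that
\[
U_\gamma(\xi\bb)=(U_\gamma\xi)\,\Phi_{\delta(\gamma)}(\bb),\qquad \xi\in H,\ \bb\in R_{\theta'},
\]
for some automorphism $\delta$ of $\Gamma$. It is \emph{strict} if $U$ is a genuine representation.
\end{defn}

\begin{rmk}\label{cocycle}
Suppose that $t\le1$, and write $H=L^2(R_\theta)p$ for a projection $p$ of trace $t$. Then $U_\gamma\xi=\Phi_\gamma(\xi)c_\gamma^*$ for partial isometries $c_\gamma\in R_\theta$, and $U$ is a representation exactly when $c_{\gamma\gamma'}=c_\gamma\Phi_\gamma(c_{\gamma'})$. Thus covariant modules are projective $1$-cocycles of $\Phi$ and of its amplifications. A $1$-equivalence is an outer conjugacy, up to an automorphism of $\Gamma$.

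In the strict case the elements $c_\gamma u_\gamma$, where $u_\gamma$ are the canonical unitaries of $R_\theta\rtimes\Gamma$, form a representation of $\Gamma$. They identify $p(R_\theta\rtimes\Gamma)p$ with $R_{\theta'}\rtimes\Gamma$. Equivalences can be reversed by taking the conjugate bimodule, and composed by relative tensor product. These operations invert and multiply the dimensions, and they preserve strictness. Hence every strict $t$-equivalence gives $R_{\theta'}\rtimes\Gamma\cong(R_\theta\rtimes\Gamma)^t$.
\end{rmk}

We now recall the Heisenberg modules. If $\kappa$ is a real alternating form on $V$, a \emph{Weyl system} for $\kappa$ is a strongly continuous family of unitaries with $\pi(v)\pi(v')=e(\frac12\kappa(v,v'))\pi(v+v')$.

\begin{lemma}\label{heis}
Let $0\ne\lambda\in D^+$ and $\varrho=\theta-\lambda$. Let $\pi$ be the irreducible Weyl system for $\kappa=\sigma(\lambda^{-1}\cdot,\cdot)$, acting on $\cS$. Let $w_m$ be unitaries on a Hilbert space $K$ such that the operators $W_m=\pi(\lambda m)\otimes w_m$ satisfy \eqref{weyl}.
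\begin{enumerate}
\item[(a)] The space $\cS\otimes K$ is an $R_\theta$-module of dimension $|\lambda|^g\dim K$. If $K$ is finite dimensional, then $\varrho$ is rational, and we call $\cS\otimes K$ a \emph{Heisenberg module}.
\item[(b)] Suppose moreover that $w$ is irreducible. Put $\Lambda_0=\{m\in\Lambda:\varrho m\in\Lambda\}$ and $L=\Lambda+\varrho\Lambda$. Then $\dim K=[\Lambda:\Lambda_0]^{1/2}$. The commutant $N$ is the weakly closed span of the pairwise orthogonal unitaries
\[
X_y=\pi(y)\otimes w_m,\qquad y\in L,
\]
where $m\in\Lambda$ is chosen with $y+\varrho m\in\Lambda$. They satisfy
\begin{equation}\label{commX}
X_yX_{y'}=e\big(\sigma(\lambda^{-1}y,y')+\sigma(\varrho m,m')\big)X_{y'}X_y .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction of $\pi$ to $\lambda\Lambda$ lies in a multiple of the regular projective representation. Its von Neumann dimension is the covolume of $\lambda\Lambda$ for the Liouville measure of $\kappa$ \cite{Ri2,Be}, which is $|\lambda|^g$. By Fell absorption, tensoring with $w$ multiplies the dimension by $\dim K$. From $\kappa(v,\lambda m)=\sigma(v,m)$ we get
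\[
w_mw_{m'}=e(\sigma(\varrho m,m'))w_{m'}w_m .
\]
Taking determinants shows that $\varrho$ is rational when $\dim K<\infty$. This proves (a).

If $w$ is irreducible, then $w_m$ is scalar for $m\in\Lambda_0$. The $w_m$ with $m\in\Lambda/\Lambda_0$ span $B(K)$, and they are eigenvectors of $\Ad w$ with distinct characters. This gives $\dim K$. The group $V$ acts on $N$ by $\Ad\pi$, and the lattice $\lambda\Lambda_0$ acts trivially, because $\pi(\lambda m)\in\T W_m$ for $m\in\Lambda_0$. So $N$ is spanned by eigenoperators of a compact torus. An eigenoperator has the form $\pi(y)\otimes x$. It commutes with all $W_{m'}$ exactly when $x\in\C w_m$ for some $m$ with $\sigma(y+\varrho m,\Lambda)\subset\Z$, that is, with $y+\varrho m\in\Lambda$. Distinct $y$ give distinct characters, hence orthogonal operators. Formula \eqref{commX} follows from the two commutation relations.
\end{proof}

\begin{prop}\label{exist}
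Let $\Gamma$ be a principal congruence subgroup of even level in case (S), or act trivially on $\Lambda/2\Lambda$ in case (Q). If \eqref{star} holds, there is a $t$-equivalence from $\theta$ to $\theta'$. In case (Q) it can be chosen strict.
\end{prop}

\begin{proof}
The factor $c\theta+d$ is multiplicative under composition. It is therefore enough to treat the generators $\theta+1$, $-\theta$ and $-1/\theta$.

Choose $q\colon\Lambda/2\Lambda\to\{\pm1\}$ with $q(m+m')=(-1)^{\sigma(m,m')}q(m)q(m')$. Then $W_m\mapsto q(m)W_m$ is an equivariant isomorphism from $R_{\theta+1}$ to $R_\theta$.

An element $j\in\GL(\Lambda)$ which reverses $\sigma$ and normalizes $\Gamma$ gives an isomorphism $W_m\mapsto W_{jm}$ from $R_{-\theta}$ to $R_\theta$. It is equivariant up to an automorphism of $\Gamma$. In case (S) any $j$ reversing $\sigma$ will do, and in case (Q) we take right multiplication by $\mathbf j$.

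Finally, apply Lemma \ref{heis} with $\lambda=\theta$ and $K=\C$. The module $\cS$ has dimension $|\theta|^g$, and the operators $X_y=\pi(y)$, $y\in\Lambda$, identify its commutant with a right action of $R_{-1/\theta}$. The metaplectic representation satisfies $U_\gamma\pi(v)U_\gamma^*=\pi(\gamma v)$, so it makes $\cS$ an equivalence. In case (Q) it restricts to a genuine representation of $G$, because $\Sp(n,1)$ is simply connected.
\end{proof}

\section{Superrigidity}

Our main theorem states that the gauge action lifts to every irreducible covariant module. The infinitesimal generators of the lift form a connection with constant curvature $\kappa$.

\begin{thm}\label{main}
Let $\Gamma$ be of type (S) or (Q), let $\theta$ be irrational, and let $H$ be an irreducible covariant module over $R_\theta$. Then there is a Weyl system $\pi$ on $H$, for some $\Gamma$-invariant alternating form $\kappa$, such that
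\begin{equation}\label{conn}
\pi(v)\aa\pi(v)^*=\alpha_v(\aa),\qquad U_\gamma\pi(v)U_\gamma^*\in\T\,\pi(\gamma v)
\end{equation}
for all $v\in V$, $\aa\in R_\theta$ and $\gamma\in\Gamma$. If $\kappa=0$, then $H\cong L^2(R_\theta)\otimes K$ with $K$ finite dimensional. Otherwise $H$ is a Heisenberg module $\cS\otimes K$, with $\pi$ acting on the first factor.
\end{thm}

It leads to a converse of Proposition \ref{exist}.

\begin{thm}\label{class}
Let $\theta,\theta'$ be irrational, and suppose that there is a $t$-equivalence from $\theta$ to $\theta'$.
\begin{enumerate}
\item[(a)] If $\Gamma$ is of type (S), or if it is of type (Q) and $\theta$ is not quadratic, then \eqref{star} holds.
\item[(b)] If $\Gamma$ is of type (Q) and $\theta$ is quadratic, then $t^{2/g}$ is a totally positive element of $\Z+\Z\theta+\Z\theta^2$.
\end{enumerate}
Moreover, for $\Gamma=\Sp(2g,\Z)$ with $g\ge2$, a $1$-equivalence from $\theta$ to $\theta'$ exists if and only if $\theta'\equiv\pm\theta\pmod 2$.
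\end{thm}

We fix an irreducible covariant module $H$ and construct $\pi$ in three steps. Let $\tau_N$ be the normalized trace of $N$.

\begin{notation}
For $v\in V$ put
\[
\cE_v=\{T\in B(H): T\aa=\alpha_v(\aa)T\text{ for all }\aa\in R_\theta\}.
\]
Then $\cE_0=N$, $\cE_v^*=\cE_{-v}$, $\cE_v\cE_{v'}\subset\cE_{v+v'}$ and $U_\gamma\cE_vU_\gamma^*=\cE_{\gamma v}$. The inner product $\tau_N(T'^*T)$ on $\cE_v$ is preserved by $\Ad U_\gamma$.

Write $H=p(L^2(R_\theta)\otimes\C^r)$, where $p$ is a projection in the commutant $\tilde N$ of $R_\theta$. Let $A_v$ be the unitary induced by $\alpha_v$ on $L^2(R_\theta)\otimes\C^r$. The map $T\mapsto TA_v^*$ embeds $\cE_v$ isometrically into $L^2(\tilde N)$, and the image of the operator norm unit ball is closed. The contractions $T_v=pA_vp$ belong to $\cE_v$ and depend $*$-strongly continuously on $v$, with $T_0=1$.

For $y\in V$, let $\cX_y$ be the space of bounded Borel maps $F\colon G\to B(H)$, modulo null sets, such that
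\[
F(k)\in\cE_{k^{-1}y},\qquad F(k\gamma)=U_\gamma^*F(k)U_\gamma\qquad(k\in G,\ \gamma\in\Gamma).
\]
It carries the inner product $\int_{G/\Gamma}\tau_N(F'^*F)$, where $G/\Gamma$ has mass one. The maps bounded by $1$ form a complete convex subset. The stabilizer of $y$ acts on $\cX_y$ by $(lF)(k)=F(l^{-1}k)$. This gives a measurable, hence continuous, unitary representation on the completion.
\end{notation}

The first step shows that invariant sections are essentially unique.

\begin{lemma}\label{moore}
\begin{enumerate}
\item[(a)] An element of $\cX_0$ fixed by a non-compact closed subgroup of $G$ is a constant scalar.
\item[(b)] Let $Y\subset V\times V$ be a $G$-invariant open set of regular pairs. Let $\phi\colon Y\to N$ be a bounded Borel map with $\phi(\gamma z)=U_\gamma\phi(z)U_\gamma^*$ almost everywhere, for each $\gamma\in\Gamma$. Then $\phi(z)$ is a scalar for almost every $z$.
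\end{enumerate}
\end{lemma}

\begin{proof}
The completion of $\cX_0$ is a unitary representation of $G$. By the Howe--Moore theorem \cite{HM}, a vector fixed by a non-compact closed subgroup is fixed by $G$. It is then a constant map, whose value lies in $N^\Gamma=\C$. This proves (a).

For (b), redefine $\phi$ to be $0$ on a $\Gamma$-invariant null set, so that it is equivariant everywhere. For each $z\in Y$, the map $k\mapsto\phi(k^{-1}z)$ belongs to $\cX_0$ and is fixed by the stabilizer of $z$. By Lemma \ref{groups}(b) and part (a), it is a scalar almost everywhere. Since $G$ preserves Lebesgue measure on $Y$, Fubini's theorem gives the claim.
\end{proof}

The second step produces equivariant intertwiners. This is where property (T) is used.

\begin{prop}\label{section}
There are a non-empty, connected, $G$-invariant open set $\Omega$ of regular vectors and a Borel map $u\colon\Omega\to\mathrm U(H)$ such that
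\[
u(x)\in\cE_x,\qquad u(\gamma x)=U_\gamma u(x)U_\gamma^*
\]
for all $\gamma\in\Gamma$ and almost all $x$. We can take $\Omega=V\setminus\{0\}$ in case (S), and $\Omega=\{x:0<\langle x,x\rangle<r_0^2\}$ for some $r_0>0$ in case (Q).
\end{prop}

\begin{proof}
Fix a regular vector $x_0$, with $\langle x_0,x_0\rangle=1$ in case (Q). Let $P_0\subset P$ be as in Lemma \ref{groups}(a), where $P$ is the stabilizer of $x_0$. Choose a Borel fundamental domain $E\subset G$ for $G/\Gamma$. For $r>0$ define $F_r\in\cX_{rx_0}$ by
\[
F_r(k\gamma)=U_\gamma^*\,T_{rk^{-1}x_0}\,U_\gamma,\qquad k\in E,\ \gamma\in\Gamma .
\]
We claim that $(lF_r,F_r)\to1$ as $r\to0$, uniformly for $l$ in any compact set $C\subset P$. Given $\epsilon>0$, take a compact set $E_0\subset E$ of measure larger than $1-\epsilon$. For $l\in C$, consider the set of $k\in E_0$ such that $l^{-1}k=k'\gamma$ with $k'\in E_0$ and $\gamma\in\Gamma$. It has measure larger than $1-2\epsilon$, and $\gamma$ ranges in the finite set $\Gamma\cap E_0^{-1}C^{-1}E_0$. On this set the integrand of $(lF_r,F_r)$ is
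\[
\tau_N\big(T_{rk^{-1}x_0}^*\,U_\gamma^*\,T_{rk'^{-1}x_0}\,U_\gamma\big).
\]
It tends to $1$ uniformly, because $T_v\to1$ $*$-strongly as $v\to0$. Elsewhere the integrand has modulus at most $1$. The claim follows.

Let $F_r^0$ be the orthogonal projection of $F_r$ onto the $P_0$-invariant vectors. Since $P_0$ is normal, the orthogonal complement of these vectors is a representation of $P$ without $P_0$-invariant vectors. By relative property (T) and the claim, there is $r_0>0$ such that $F_r$ does not lie in this complement for $0<r<r_0$. Thus $F_r^0\neq0$ for these $r$. Moreover $F_r^0$ lies in the closed convex hull of $P_0F_r$, so it belongs to $\cX_{rx_0}$.

If $F,F'\in\cX_{rx_0}$ are $P_0$-invariant, then the pointwise products $F^*F'$ and $F'F^*$ are $P_0$-invariant elements of $\cX_0$. They are constant scalars by Lemma \ref{moore}(a). Hence $F_r^0/\|F_r^0\|$ takes unitary values, and it spans the $P_0$-invariant elements of $\cX_{rx_0}$. The perfect group $P$ acts on this line by a character, so it acts trivially. Consequently
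\[
F_r^0(k)/\|F_r^0\|=u(rk^{-1}x_0)
\]
almost everywhere, for a Borel map $u$ on the orbit $Grx_0$. On that orbit $u$ has the required properties.

In case (S) the orbit is $V\setminus\{0\}$, and a single value of $r$ suffices. In case (Q), Witt's theorem identifies $\Omega$ with $(0,r_0)\times P\backslash G$. In a direct integral of representations, the projection onto the invariant vectors is the direct integral of the corresponding projections. Therefore $F_r^0(k)$ can be chosen jointly Borel in $(r,k)$, and $u$ is Borel on $\Omega$.
\end{proof}

The third step extends these intertwiners to the whole of $V$. We denote by a bar the image of a unitary in the Polish group $\mathrm{PU}(H)=\mathrm U(H)/\T$.

\begin{prop}\label{homom}
There is a continuous homomorphism $\chi\colon V\to\mathrm{PU}(H)$ such that $\chi(v)$ is represented by a unitary in $\cE_v$ and $\bar U_\gamma\chi(v)\bar U_\gamma^{-1}=\chi(\gamma v)$, for all $v$ and $\gamma$.
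\end{prop}

\begin{proof}
Let $Y$ be the open set of regular pairs $(x,y)$ such that $x$, $y$ and $x+y$ lie in $\Omega$. Every $x\in\Omega$ is the first entry of such a pair; in case (Q), take a short regular $y$ orthogonal to $x$. The map $(x,y)\mapsto u(x)u(y)u(x+y)^*$ is equivariant and takes values in $\cE_0=N$ almost everywhere. By Lemma \ref{moore}(b),
\begin{equation}\label{add}
\bar u(x)\bar u(y)=\bar u(x+y)\qquad\text{for almost all }(x,y)\in Y.
\end{equation}

Fix $x_1\in\Omega$. Choose $y_1$ and a ball $B$ centred at $0$ with $(x_1+3B)\times(y_1+3B)\subset Y$. For every $v\in B$, equation \eqref{add} gives $\bar u(x+v)\bar u(y)=\bar u(x)\bar u(y+v)$, that is,
\[
\bar u(x)^{-1}\bar u(x+v)=\bar u(y+v)\bar u(y)^{-1},
\]
for almost all $(x,y)\in(x_1+2B)\times(y_1+2B)$. The left side does not involve $y$ and the right side does not involve $x$. So both are essentially constant, with a value $\chi_{x_1}(v)$. This value is represented by a unitary in $\cE_v$, and it is a Borel function of $v$ by Fubini's theorem.

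If $v$, $v'$ and $v+v'$ lie in $B$, then evaluating at almost any $x\in x_1+B$ gives $\chi_{x_1}(v+v')=\chi_{x_1}(v)\chi_{x_1}(v')$. Hence $\chi_{x_1}$ extends uniquely to a homomorphism on $V$. Being Borel, it is continuous.

This homomorphism is characterized by the relation $\bar u(x+v)=\bar u(x)\chi_{x_1}(v)$, valid for each small $v$ and almost all $x$ near $x_1$. It is thus locally constant in $x_1$, and it is independent of $x_1$ because $\Omega$ is connected. The same characterization and the equivariance of $u$ give $\chi_{\gamma x_1}(\gamma v)=\bar U_\gamma\chi_{x_1}(v)\bar U_\gamma^{-1}$, which is the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Bargmann's theorem \cite{Ba}, $\chi$ lifts to a Weyl system $\pi$ for some alternating form $\kappa$. It satisfies \eqref{conn}. The form $\kappa$ is determined by the commutators of $\chi$, so it is $\Gamma$-invariant. As $D$ is a division algebra, either $\kappa=0$ or $\kappa=\sigma(\lambda^{-1}\cdot,\cdot)$ with $0\ne\lambda\in D^+$.

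Suppose that $\kappa=0$. Then $\pi(v)=\int_Ve(\sigma(v,x))\,d\mu(x)$ for a projection valued measure $\mu$, and conjugation by $W_m$ translates $\mu$ by $m$. Let $K$ be the spectral subspace of a fundamental domain for $\Lambda$. Then $H=\bigoplus_mW_mK\cong L^2(R_\theta)\otimes K$, and $\dim K=\dim_{R_\theta}H$ is finite.

Suppose that $\kappa\neq0$. By the Stone--von Neumann theorem, $H=\cS\otimes K$ with $\pi$ acting irreducibly on $\cS$. The operator $\pi(\lambda m)^*W_m$ commutes with $\pi(V)$, so it equals $1\otimes w_m$ for a unitary $w_m$. Lemma \ref{heis}(a) shows that $K$ is finite dimensional.
\end{proof}

To classify the actions we must compare two families of generators of the commutant. Given a $t$-equivalence from $\theta$ to $\theta'$, let $X'_m\in N$ be the right multiplication by $W_m\in R_{\theta'}$.

\begin{lemma}\label{monomial}
Let $H$ be a $t$-equivalence and let $L\subset\Lambda\otimes\Q$ be a $\Gamma$-invariant lattice. Suppose that $N$ is the weakly closed span of pairwise orthogonal unitaries $X_y$, $y\in L$, such that $X_yX_{y'}\in\T X_{y+y'}$ and $U_\gamma X_yU_\gamma^*\in\T X_{\gamma y}$. Then there is a group isomorphism $j\colon L\to\Lambda$ with $X_y\in\T X'_{jy}$ and $j\gamma=\delta(\gamma)j$.
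\end{lemma}

\begin{proof}
Let $S(y)\subset\Lambda$ be the support of the expansion of $X_y$ in the basis $(X'_m)$. The moduli of the coefficients are square summable and invariant under $\delta(\Gamma_y)$. So the points of $S(y)$ have finite $\delta(\Gamma_y)$-orbits. For regular $y$, parts (c) and (d) of Lemma \ref{groups} give $S(y)\subset f(Dy)$.

Choose $y'\in L$ such that $(y,y')$ is a regular pair. Then $y'$ and $y+y'$ are regular, and $y,y'$ are linearly independent over $D$. Since $f(Dy)\cap f(Dy')=0$, no cancellation occurs in the product $X_yX_{y'}$. Therefore
\[
S(y)+S(y')=S(y+y')\subset f\big(D(y+y')\big).
\]
If $f(sy)\in S(y)$ and $f(s'y')\in S(y')$ with $s,s'\in D$, this forces $s=s'$. Hence $S(y)$ is a single point.

The regular vectors form an open cone, so those in $L$ generate $L$. It follows that $X_y\in\T X'_{jy}$ for all $y$, where $j$ is a homomorphism. It is injective by orthogonality and surjective because the $X_y$ span $N$. Its equivariance follows from that of the two families.
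\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Let $H$ be a $t$-equivalence. All non-zero $\Gamma$-orbits in $\Lambda$ are infinite, so the only non-zero finite dimensional $\Gamma$-invariant subspace of $N$ is $\C1$. In particular $H$ is irreducible, and Theorem \ref{main} applies. The commutant of $\pi(V)$ in $N$ is $\Gamma$-invariant, and in both cases of that theorem it embeds in $B(K)$. It is therefore equal to $\C1$.

\emph{The case $\kappa=0$.} The commutant just considered is that of the restriction of $\mu$ to $K$. Hence $K=\C\xi_0$ and $t=1$. Define $X_y\in N$, for $y\in\Lambda$, by $X_y\aa\xi_0=\aa W_y\xi_0$. The eigenlines of $\pi$ are the lines $\C W_m\xi_0$, and $U_\gamma$ permutes them by \eqref{conn}. So $U_\gamma\xi_0\in\T W_m\xi_0$ for some $m$ depending on $\gamma$. This yields
\begin{equation}\label{flat}
U_\gamma X_yU_\gamma^*\in e(\theta\Z)\,X_{\gamma y}.
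\end{equation}
Lemma \ref{monomial} applies with $L=\Lambda$. Comparing commutators, we find that
\begin{equation}\label{forms}
\theta'\sigma(jz,jz')-\theta''\sigma(z,z')\in\Z\qquad(z,z'\in\Lambda),
\end{equation}
where $j\in\GL(\Lambda)$ and $\theta''=\theta$.

\emph{The case $\kappa\ne0$.} Now $w$ is irreducible, and we are in the situation of Lemma \ref{heis}(b). From \eqref{conn} we get $U_\gamma(1\otimes w_m)U_\gamma^*\in\T(1\otimes w_{\gamma m})$, so Lemma \ref{monomial} applies with $L=\Lambda+\varrho\Lambda$. The form $\sigma(j\cdot,j\cdot)$ is rational and $\Gamma$-invariant. It thus equals $\sigma(s\,\cdot,\cdot)$ for a rational $s\in D^+$. Comparing \eqref{commX} with the commutators of the $X'_m$ shows that $\lambda^{-1}+\theta's$ is rational.

Write $\varrho=\varrho_0+\varrho_1$ with $\varrho_0\in\Q$ and $\varrho_1\in\Q\mathbf j+\Q\mathbf k$, where $\varrho_1=0$ in case (S). Then
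\[
\lambda^{-1}=\frac{\theta-\varrho_0+\varrho_1}{|\lambda|^2},\qquad |\lambda|^2=(\theta-\varrho_0)^2+|\varrho_1|^2 .
\]
If $\varrho_1\ne0$, the three numbers $1$, $|\lambda|^{-2}$ and $\theta|\lambda|^{-2}$ lie in $\Q+\Q\theta'$. Hence $|\lambda|^2$, $1$ and $\theta$ are rationally dependent, and $\theta$ is quadratic.

Under the hypotheses of (a) we therefore have $\varrho=-d/c$, with $c>0$ and $c,d$ coprime. Then $\Lambda_0=c\Lambda$, $L=c^{-1}\Lambda$ and $t=c^g|\lambda|^g=|c\theta+d|^g$. Choose integers $a,b$ with $ad-bc=1$. For $y=z/c$ with $z\in\Lambda$ we may take $m=az$. The exponent in \eqref{commX} becomes
\[
\Big(\frac1{c(c\theta+d)}-\frac{a^2d}c\Big)\sigma(z,z')\equiv-\frac{a\theta+b}{c\theta+d}\,\sigma(z,z')\pmod\Z .
\]
After identifying $L$ with $\Lambda$, we obtain \eqref{forms} again, with $\theta''=(a\theta+b)/(c\theta+d)$.

\emph{Proof of (a).} If $\sigma(j\cdot,j\cdot)$ were not proportional to $\sigma$, some rational linear functional on forms would vanish on $\sigma$ and not on $\sigma(j\cdot,j\cdot)$. Applied to \eqref{forms}, it would make $\theta'$ rational. As both forms are unimodular, $\sigma(j\cdot,j\cdot)=\pm\sigma$. Thus $\pm\theta'\equiv\theta''\pmod1$, and \eqref{star} follows.

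\emph{Proof of (b).} There is nothing to prove if $\kappa=0$. Otherwise, the form $\sigma(\varrho\,\cdot,\cdot)$ on $\Lambda$ is, up to signs, the orthogonal sum of $n+1$ copies of one rational alternating form on $\cO\cong\Z^4$. In a suitable basis of $\cO$, that form is the sum of $p_1/c_1$ and $p_2/c_2$ times the standard form of $\Z^2$, with both fractions in lowest terms. Put $q=c_1c_2$. Then $\dim K=q^{n+1}$, and
\[
t^{2/g}=q|\lambda|^2=q\theta^2-2q\varrho_0\theta+q|\varrho|^2 .
\]
Up to sign, $\varrho_0$ is the value of the form on $(1,\mathbf i)$, and $|\varrho|^2$ is its Pfaffian. So $q\varrho_0$ and $q|\varrho|^2$ are integers. The expression $(\theta-\varrho_0)^2+|\varrho_1|^2$ stays positive when $\theta$ is replaced by its Galois conjugate. This proves (b).

\emph{The group $\Sp(2g,\Z)$.} The relations \eqref{weyl} depend only on $\theta$ modulo $2$, and $\theta$ is $1$-equivalent to $-\theta$ as in Proposition \ref{exist}. Conversely, let $t=1$. Since $|c\theta+d|\ne1$ when $c\ne0$, we are in the case $\kappa=0$. Hence $\pm\theta'=\theta+b$ with $b\in\Z$, where the sign is that of $\sigma(j\cdot,j\cdot)=\pm\sigma$. Write $X'_{jy}=\zeta(y)X_y$. Relations \eqref{weyl} and \eqref{flat} give
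\[
\zeta(y+y')=(-1)^{b\sigma(y,y')}\zeta(y)\zeta(y'),\qquad \zeta(\gamma y)\in e(\theta\Z)\zeta(y).
\]
The group $\Gamma$ is transitive on primitive vectors, so $\zeta$ takes on them a single value $\zeta_0$ in $\T/e(\theta\Z)$. As $g\ge2$, a symplectic basis contains a pair with $\sigma=0$ and a pair with $\sigma=1$. Therefore $\zeta_0=\zeta_0^2$ and $\zeta_0=(-1)^b\zeta_0^2$. Since $-1\notin e(\theta\Z)$, the integer $b$ is even.
\end{proof}

\section{Crossed products}

In this section $\Gamma$ is of type (Q) and acts trivially on $\Lambda/4\Lambda$, so that it is torsion free. We put $M_\theta=R_\theta\rtimes\Gamma$. For quadratic $\theta$, let $\mathfrak o_\theta$ be the order of all $u\in\Q(\theta)$ with $u(\Z+\Z\theta)\subset\Z+\Z\theta$.

\begin{thm}\label{factors}
For every irrational $\theta$, the algebra $M_\theta$ is a II$_1$ factor with property (T).
\begin{enumerate}
\item[(a)] Let $\theta$ be non-quadratic and let $\theta'$ be irrational. Then $M_{\theta'}\cong M_\theta^t$ if and only if \eqref{star} holds. In particular $\cF(M_\theta)=\{1\}$, and $M_{\theta'}\cong M_\theta$ if and only if $\theta'\equiv\pm\theta\pmod1$.
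\item[(b)] Let $\theta$ be quadratic. Then $\cF(M_\theta)$ is infinite cyclic, and
\[
\{|u|^g:u\in\mathfrak o_\theta^\times\}\subset\cF(M_\theta)\subset\{\eta^{g/2}:\eta\text{ a totally positive unit of }\Q(\theta)\}.
\]
If the fundamental unit $\varepsilon>1$ of $\Q(\theta)$ has norm $-1$ and lies in $\mathfrak o_\theta$, then $\cF(M_\theta)=\varepsilon^{g\Z}$.
\end{enumerate}
\end{thm}

For example, with $n=3$ and $\theta=(1+\sqrt5)/2$, the fundamental group is generated by $\theta^8=(47+21\sqrt5)/2$.

We need to locate $R_\theta$ inside $M_\theta$. For von Neumann subalgebras $B_1,B_2$ of a II$_1$ factor $M$, we write $B_1\prec B_2$ if $L^2(M)$ contains a non-zero $B_1$-$B_2$-subbimodule of finite dimension over $B_2$ \cite{Po3}. The same notation is used when $B_1$ lies in a corner $pMp$, with $pL^2(M)$ in place of $L^2(M)$. Lattices of $\Sp(n,1)$ are weakly amenable and bi-exact, so the following is a special case of \cite[Theorem 1.4]{PV2}.

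\begin{thm}[Popa--Vaes]\label{PV}
Let $\Gamma$ act by trace preserving automorphisms on an amenable tracial von Neumann algebra $B$. Let $p\in B\rtimes\Gamma$ be a projection, and let $B_1\subset p(B\rtimes\Gamma)p$ be an amenable von Neumann subalgebra. Then either $B_1\prec B$, or the normalizer of $B_1$ generates an amenable algebra.
\end{thm}

The next lemma is a version of \cite[Lemma 8.4]{IPP}. We give the proof in the form that we need.

\begin{lemma}\label{conj}
Let $B_1,B_2$ be irreducible regular II$_1$ subfactors of $M$, and suppose that the groups $\mathcal N_M(B_i)/\mathrm U(B_i)$ are torsion free. If $B_1\prec B_2$ and $B_2\prec B_1$, then $B_1$ and $B_2$ are unitarily conjugate.
\end{lemma}

\begin{proof}
The closed span of the $B_1$-$B_2$-subbimodules of finite right dimension is non-zero. It is invariant under the normalizer of $B_1$ on the left and under that of $B_2$ on the right, so it is all of $L^2(M)$. There is also a non-zero subbimodule of finite left dimension. Projecting onto it a suitable subbimodule of the first kind, and decomposing, we obtain an irreducible subbimodule $\cK$ of finite dimension on both sides. If $(\xi_i)$ is an orthonormal basis of $\cK$ over $B_2$, then $\sum\xi_i\xi_i^*\in L^1(M)$ commutes with $B_1$ and is a scalar. Hence $\cK^0=\cK\cap M$ is non-zero.

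Write $L^2(M)=\bigoplus_sL^2(B_1)u_s$, where $s$ runs over $\mathcal N_M(B_1)/\mathrm U(B_1)$. The summands are pairwise inequivalent $B_1$-bimodules. The elements $s$ with $u_s\cK\cong\cK$ form a subgroup. For each of them, $L^2(B_1)u_s$ embeds in the finite index bimodule $\cK\otimes_{B_2}\overline{\cK}$, by Frobenius reciprocity. So this subgroup is finite, hence trivial. It follows that $u_s\cK\perp\cK$ for $s\ne1$, which means that $xy^*\in B_1$ for all $x,y\in\cK^0$. In the same way $x^*y\in B_2$.

By polar decomposition, $\cK^0$ contains a non-zero partial isometry $v$. We may cut it down so that $vv^*$ has trace $1/r$ for an integer $r$. Choose partial isometries $a_1,\dots,a_r\in B_1$ and $b_1,\dots,b_r\in B_2$ with $a_i^*a_i=vv^*$, $b_ib_i^*=v^*v$ and $\sum a_ia_i^*=\sum b_i^*b_i=1$. Then $u=\sum a_ivb_i$ is a unitary in $\cK^0$. Therefore $u^*B_1u\subset B_2$ and $uB_2u^*\subset B_1$.
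\end{proof}

\begin{proof}[Proof of Theorem \ref{factors}]
Let $\gamma\ne1$, and suppose that $x\in R_\theta$ satisfies $x\Phi_\gamma(\aa)=\aa x$ for all $\aa$. The moduli of the Fourier coefficients of $x$ are invariant under translation by the infinite group $(\gamma-1)\Lambda$, so $x=0$. Thus the action is outer. Hence $M_\theta$ is a II$_1$ factor, and $R_\theta$ is an irreducible regular subfactor whose normalizer modulo $\mathrm U(R_\theta)$ is $\Gamma$.

The group $G$ has property (T). So does the pair $(V\rtimes G,V)$, because $G$ preserves no probability measure on the projective space of $V^*$ \cite{BHV}. Therefore the lattice $\Lambda\rtimes\Gamma$ of $V\rtimes G$ has property (T). On any $M_\theta$-bimodule, conjugation by the unitaries $W_mu_\gamma$ is a genuine representation of $\Lambda\rtimes\Gamma$, and its invariant vectors are the central vectors. So $M_\theta$ has property (T) in the sense of \cite{CJ}. In particular it is not amenable.

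We claim that $M_{\theta'}\cong M_\theta^t$ if and only if there is a strict $t$-equivalence from $\theta$ to $\theta'$. One implication is Remark \ref{cocycle}. For the other we may assume by symmetry that $t\le1$, and identify $M_{\theta'}$ with $pM_\theta p$ for a projection $p\in R_\theta$ of trace $t$. Both $R_{\theta'}$ and $pR_\theta p$ are amenable, irreducible and regular in this factor, with quotient group $\Gamma$. Theorem \ref{PV}, applied to each of the two crossed product decompositions, gives $R_{\theta'}\prec pR_\theta p$ and $pR_\theta p\prec R_{\theta'}$. By Lemma \ref{conj} we may assume that $R_{\theta'}=pR_\theta p$.

Comparing the normalizers, we find an automorphism $\delta$ of $\Gamma$ such that the canonical unitaries of $M_{\theta'}$ satisfy $u'_{\delta(\gamma)}\in R_\theta u_\gamma$. Then $H=L^2(R_\theta)p$, with $U_\gamma\xi=u_\gamma\xi(u'_{\delta(\gamma)})^*$, is a strict $t$-equivalence. This proves the claim.

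The equivalence in (a) now follows from Theorem \ref{class}(a) and Proposition \ref{exist}. For the two consequences, note that $t=1$ forces $c=0$ in \eqref{star}, and that only $\pm1\in\GL(2,\Z)$ fix a non-quadratic irrational number.

Let $\theta$ be quadratic. For $u\in\mathfrak o_\theta^\times$, write $u=c\theta+d$ and $u\theta=a\theta+b$. This defines a matrix in $\GL(2,\Z)$ which fixes $\theta$, so $|u|^g\in\cF(M_\theta)$ by Proposition \ref{exist}. Conversely, let $t\in\cF(M_\theta)$ and $\eta=t^{2/g}$. By Theorem \ref{class}(b), $\eta$ is totally positive, and all its integer powers lie in the finitely generated group $\Z+\Z\theta+\Z\theta^2$. Hence $\eta$ and $\eta^{-1}$ are algebraic integers, and both inclusions in (b) hold. By Dirichlet's unit theorem the two outer groups are infinite cyclic, and so is $\cF(M_\theta)$. If $\varepsilon$ has norm $-1$, the totally positive units are the powers of $\varepsilon^2$. If moreover $\varepsilon\in\mathfrak o_\theta$, both outer groups are equal to $\varepsilon^{g\Z}$.
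\end{proof}

\end{document}
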